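# A proof of Knuth's conjecture on the number of pseudoline arrangements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B_n$ be the number of simple arrangements of $n$ pseudolines. Knuth conjectured in 1992 that $\log_2 B_n\le\binom n2+o(n^2)$. The best known bound was $0.6496\,n^2$. We prove the conjecture and improve it to $0.4858\,n^2+O(n)$. The proof cuts along one pseudoline to obtain a recursion for the spectral norm of a transfer matrix, and solves the recursion with a Hardy inequality. We also prove that $n^{-2}\log_2B_n$ converges.

## 1. Introduction

Let $B_n$ count simple arrangements of $n$ pseudolines with a marked unbounded cell, up to isomorphism. Equivalently, it counts commutation classes of reduced words of the longest permutation in $S_n$, or rhombic tilings of a regular $2n$-gon [2, 9]. All logarithms are binary. Put
$$c^-=\liminf_{n\to\infty} n^{-2}\log B_n,\qquad c^+=\limsup_{n\to\infty} n^{-2}\log B_n .$$
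Knuth [2] conjectured that $c^+\le 1/2$; see also [5, 7].

### Previous results

| Source | Upper bound on $c^+$ |
|---|---|
| Knuth 1992 [2] | 0.7925 |
| Felsner 1997 [3] | 0.6975 |
| Felsner and Valtr 2011 [4] | 0.6572 |
| Dallant 2025 [5] | 0.6496 |

The best lower bound is $c^->0.2721$, due to Cortés Kühnast, Dallant, Felsner and Scheucher [6]. Whether $c^-=c^+$ is stated as open in [5].

The bounds in [2, 4, 5] estimate the maximum number of ways to insert one more pseudoline into an arrangement. This maximum is $\Omega(2.083^n)$ [5], so that method cannot prove the conjecture.

An extended abstract of Samuel [8] announces, without proofs, inequalities that would answer both questions. Its upper bound is false: it would give $B_{13}\le 2\cdot3^{38}<2.71\cdot10^{18}$, whereas $B_{13}>2.75\cdot10^{18}$ [7, Table 1].

### New results

For $w\in S_n$, let $\ell(w)$ be its number of inversions and $C(w)$ the number of commutation classes of its reduced words.

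**Theorem 1 (Knuth's conjecture).** Every $w\in S_n$ satisfies $C(w)\le 2^{\ell(w)+n}/(n+1)$. In particular,
$$B_n\le \frac{2^{\binom{n+1}2}}{n+1}.$$

**Theorem 2.** Every $w\in S_n$ satisfies $C(w)\le(100/51)^{\ell(w)+n}$. Hence $c^+<0.4858$.

**Theorem 3.** The limit $c=\lim n^{-2}\log B_n$ exists.

Thus $B_n=2^{(c+o(1))n^2}$ with $0.2721<c<0.4858$. The same asymptotics hold for simple abstract order types and for uniform oriented matroids of rank 3, whose numbers differ from $B_n$ by factors $2^{O(n\log n)}$. We do not determine $c$.

### Method and credit

Biedl, Chambers, Kostitsyna and Rote [1] sweep an arrangement with a rope and a dual rope that move together. The dual rope is a cut meeting every pseudoline once, and it always advances across the lowest crossing it can pass. They use this sweep to keep the rope short.

Once their sweep reaches the pseudoline that starts on top, it follows that pseudoline to its end. Lemma 4 similarly splits sweeps between any two cuts along one pseudoline, which gives a recursion for the matrix counting all such sweeps. We estimate this matrix in the $\ell^2$ operator norm, which treats the two directions of the sweep symmetrically.

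Several ingredients have precedents. Cutting along one pseudoline goes back to Knuth [2], and Felsner and Valtr [4] gain from reading a cut in both directions. As a word, the greedy sweep is the lexicographic normal form of Anisimov and Knuth [10]. Our matrices represent elements of the nilCoxeter algebra of Fomin and Stanley [11]. Theorem 3 has a separate proof, whose passage to locally affine height functions is inspired by Cohn, Kenyon and Propp [12].

## 2. The sweep recursion

View $\pi\in S_n$ as the bottom-to-top order of $n$ wires along a cut. The *letter* $i$ swaps the entries in positions $i$ and $i+1$. It is *allowed* if $\pi_i<\pi_{i+1}$.

A *route* from $\pi$ to $\sigma$ is a word of successively allowed letters that transforms $\pi$ into $\sigma$. Its length is $\ell(\sigma)-\ell(\pi)$. Two routes are *equivalent* if they differ by exchanges of consecutive letters $i,j$ with $|i-j|\ge2$. Let $C(\pi,\sigma)$ be the number of equivalence classes. Then $C(w)=C(\mathrm{id},w)$ and $B_n=C(\mathrm{id},\,n\cdots21)$.

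A class is a wiring diagram between two cuts. Its *greedy route* is its lexicographically smallest member. This is the bottom-first greedy dual sweep of [1, Section 4]. By minimality, no letter $j$ of a greedy route is immediately followed by a letter $i\le j-2$.

Call a letter of a route *low* if it swaps two wires currently below wire $n$, *middle* if it involves wire $n$, and *high* otherwise.

**Lemma 4.** A greedy route consists of low letters, then middle letters, then high letters.

*Proof.* Wire $n$ can only move down. Suppose it is in position $p$ between two consecutive letters. The earlier letter equals $p$ if it is middle, and is at least $p+1$ if it is high. The later letter equals $p-1$ if it is middle, and is at most $p-2$ if it is low. So each of the successions middle–low, high–low and high–middle would drop by at least 2. ∎

Fix $x>0$ and define the $n!\times n!$ matrix
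$$G_n(\pi,\sigma)=C(\pi,\sigma)\,x^{\ell(\sigma)-\ell(\pi)},\qquad G_0=(1).$$
Write $\|\cdot\|$ for the Euclidean norm and its operator norm, and put
$$t_n=x^n\|G_n\|.$$
Then $t_0=1$ and all $t_n$ are positive. An entry of a matrix is at most its norm, so
$$C(w)\le x^{-\ell(w)-n}\,t_n\qquad(w\in S_n).\tag{1}$$

**Proposition 5.** For $n\ge1$, let $A_n$ be the symmetric matrix indexed by $0\le a,b\le n-1$ with
$$A_n(a,b)=\begin{cases}t_at_b&\text{if }a+b\ge n-1,\\0&\text{otherwise.}\end{cases}$$
Then $t_n\le x\|A_n\|$.

*Proof.* We use two standard facts. The norm of a nonnegative matrix is monotone in its entries. The norm of a block matrix is at most the norm of the matrix formed by the norms of its blocks.

Let $G^{ab}$ be the block of $G_n$ whose rows $\pi$ have exactly $a$ entries below $n$, and whose columns $\sigma$ have exactly $b$ entries above $n$. Deleting the entry $n$, written $\pi\mapsto\bar\pi$, identifies both index sets with $S_{n-1}$.

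In this block, wire $n$ moves from position $a+1$ to position $n-b$. So every route has $d=a+b-(n-1)$ middle letters, and $G^{ab}=0$ if $d<0$.

Let $d\ge0$. Define matrices $D_a$ and $U_b$ on $S_{n-1}$ like $G_{n-1}$, but allowing only swaps within the lowest $a$ positions and within the highest $b$ positions, respectively. Whether a swap is allowed depends only on relative order. Fixing the entries in the other positions therefore exhibits $D_a$ as a direct sum of copies of $G_a$, and $U_b$ as a direct sum of copies of $G_b$. Thus
$$\|D_a\|=\|G_a\|,\qquad \|U_b\|=\|G_b\|.$$

Take a class of routes from $\pi$ to $\sigma$, split its greedy route by Lemma 4, and delete wire $n$.

- The low part becomes a route from $\bar\pi$ to some $\rho\in S_{n-1}$, within the lowest $a$ positions.
- The middle part is determined by $a$ and $b$, and leaves $\rho$ unchanged.
- The high part becomes a route from $\rho$ to $\bar\sigma$, within the highest $b$ positions.

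The classes of the low and high parts determine the original class. Hence $G^{ab}\le x^dD_aU_b$ entrywise, and
$$\|G^{ab}\|\le x^d\|G_a\|\,\|G_b\|=x^{-(n-1)}t_at_b .$$
It follows that $\|G_n\|\le x^{-(n-1)}\|A_n\|$. ∎

## 3. Proof of Knuth's conjecture

We need a finite variant of Hardy's inequality. Its proof follows the classical telescoping argument [13, Theorem 326].

**Lemma 6.** Let $y\in\mathbb R^n$, and define $z\in\mathbb R^n$ by
$$z_s=\frac1s\sum_{j=1}^s\frac{y_j}{n+1-j}.$$
Then $\|z\|\le\frac2{n+1}\|y\|$.

*Proof.* With $z_0=0$, we have $y_s=(n+1-s)\big(sz_s-(s-1)z_{s-1}\big)$. Using $z_sz_{s-1}\le(z_s^2+z_{s-1}^2)/2$, we obtain
$$\langle y,z\rangle\ge\sum_{s=1}^n\Big[(n+1-s)s-\frac{(n+1-s)(s-1)}2-\frac{(n-s)s}2\Big]z_s^2 .$$
Each bracket equals $(n+1)/2$. By Cauchy–Schwarz, $\|y\|\|z\|\ge\frac{n+1}2\|z\|^2$. ∎

*Proof of Theorem 1.* Take $x=1/2$. We show by induction that $t_n\le1/(n+1)$. This holds for $n=0$.

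Suppose it holds for all indices below $n$. Substitute $s=a+1$ and $j=n-b$, so that the condition $a+b\ge n-1$ becomes $j\le s$. The corresponding entry of $A_n$ is at most $1/(s(n+1-j))$. So $A_n$, with its columns reversed, is dominated entrywise by the matrix of the map $y\mapsto z$ in Lemma 6.

Hence $\|A_n\|\le2/(n+1)$, and Proposition 5 gives $t_n\le1/(n+1)$. Now apply (1). ∎

## 4. A constant below 1/2

The Schur test says that a symmetric nonnegative matrix $A$ has norm at most $\mu$ if $Af\le\mu f$ for some positive vector $f$. Apply it to $A_n$ with $f_a=F_a/t_a$. By Proposition 5, we have $t_n\le x\mu$ whenever there are positive numbers $F_0,\dots,F_{n-1}$ with
$$t_a^2\sum_{b=n-1-a}^{n-1}F_b\le\mu F_a\qquad(0\le a\le n-1).\tag{2}$$

*Proof of Theorem 2.* Take $x=0.51$ and $K=1.685$. We claim that
$$t_n^2\le\frac K{(n+1)(2n+1)}\qquad(n\ge0).\tag{3}$$
This gives $t_n\le1$ for $n\ge1$. The theorem then follows from (1), since $\frac12\log(100/51)<0.4858$.

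**The cases $n\le10$.** Put $\tau_0=1$ and use the following table, in which all decimals are exact.

| $n$ | $F_0,\dots,F_{n-1}$ | $\mu$ | $\tau_n$ |
|---|---|---|---|
| 1 | 1 | 1 | 0.2601 |
| 2 | 32, 21 | 0.657 | 0.1123 |
| 3 | 100, 57, 48 | 0.48 | 0.06 |
| 4 | 100, 53, 39, 37 | 0.373 | 0.0362 |
| 5 | 100, 52, 36, 30, 30 | 0.301 | 0.0236 |
| 6 | 100, 51, 35, 28, 24, 25 | 0.25 | 0.0163 |
| 7 | 100, 50, 33, 25, 22, 20, 22 | 0.22 | 0.0126 |
| 8 | 100, 48, 32, 24, 21, 18, 16, 19 | 0.19 | 0.0094 |
| 9 | 100, 48, 30, 22, 17, 15, 14, 14, 17 | 0.17 | 0.0076 |
| 10 | 100, 46, 29, 20, 15, 13, 12, 12, 12, 16 | 0.16 | 0.0067 |

Direct multiplication verifies three facts in each row:

- For every $a<n$, the product of $\tau_a$ and the sum of the last $a+1$ entries of $F$ is at most $\mu F_a$.
- $x^2\mu^2\le\tau_n$.
- $(n+1)(2n+1)\tau_n\le K$.

By (2) and induction, the first two give $t_n^2\le\tau_n$. The third then gives (3).

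**The cases $n\ge11$.** Assume (3) for all smaller indices. Let
$$p_j=4^{-j}\binom{2j}j,\qquad F_b=\frac{p_b\,p_{n-1-b}}{b+1}.$$
For $a+b=n-1$, put $\Phi_a=(2a+1)p_ap_b$, and put $\Phi_{-1}=0$. Since $p_{j+1}/p_j=(2j+1)/(2j+2)$,
$$\Phi_a-\Phi_{a-1}=p_ap_b\Big(2a+1-2a\,\frac{2b+1}{2b+2}\Big)=nF_b .$$
Telescoping gives
$$\sum_{b=n-1-a}^{n-1}F_b=\frac{\Phi_a}n=\frac{(a+1)(2a+1)}n\,F_a .$$
So (2) holds with $\mu=K/n$, and $t_n^2\le x^2K^2/n^2$. This implies (3), because
$$x^2K\Big(1+\frac1n\Big)\Big(2+\frac1n\Big)\le0.2601\cdot1.685\cdot\frac{276}{121}<1.\qquad∎$$

## 5. Existence of the limit

We first reduce to tilings with a fixed number $k$ of edge directions. We then build large tilings from pieces of small ones. The pieces fit together only approximately, and we show that repairing the errors loses few tilings.

### 5.1 Tilings and arcs

Fix $k\ge3$ and pairwise non-parallel unit vectors $v_1,\dots,v_k$ in the open upper half-plane. Let $P=\sum_i[0,v_i]$, a convex $2k$-gon. A *tiling of order $m$* is an edge-to-edge tiling of $P$ by rhombi whose sides are translates of the vectors $v_i/m$. Let $Z(m)$ be the number of such tilings.

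Place $m$ *terminals* on each side of $P$. Match the terminals on the two sides parallel to $v_i$ in non-crossing order, and give these pairs color $i$. An *arc system of order $m$* joins each matched pair by an arc in $P$. We require finitely many intersections and self-intersections, all of them transversal double points. The system is *reduced* if its arcs are simple, arcs of different colors cross exactly once, and arcs of the same color are disjoint.

We use the standard duality (see Elnitsky [9]). Tilings of order $m$ correspond bijectively to isotopy classes of reduced systems, with tiles corresponding to crossings and vertices to faces. They also correspond to commutation classes for the permutation that reverses the order of $k$ increasing blocks of length $m$.

Appending a fixed word is injective on commutation classes. Hence $Z(m)\le B_{km}$, and $B_n$ is nondecreasing. In particular,
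$$L_k=\limsup_{m\to\infty} m^{-2}\log Z(m)$$
is finite.

A *map* is a connected graph embedded in the oriented sphere, up to orientation-preserving homeomorphism. A reduced system has $N_m=\binom k2m^2$ crossings. Together with $\partial P$, it forms a map with $E_m=2N_m+3km$ edges.

**Lemma 7.** Let $r\ge1$. Consider maps with at most $E_m+r$ edges that can be drawn so as to contain $\partial P$ and an arc system of order $m$, whose crossings are vertices of degree 4. Their number is at most
$$Z(m)\,2^{O(r\log(2+E_m/r))},$$
with an absolute implied constant.

*Proof.* First fix any map with $E\ge1$ edges. Adding $j$ edges without adding vertices means inserting non-crossing chords in its faces. These are determined by the number of chord ends in each of the $2E$ corners, together with a parenthesis word. So there are at most $4^j\binom{2E+2j}{2j}$ possibilities. By planar duality, the same bound applies to undoing $j$ contractions of non-loop edges.

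A connected minor of a map can be obtained by contracting a forest and then deleting edges. Hence the fixed map is an embedded minor of at most $2^{O(r\log(2+E/r))}$ maps with at most $E+2r$ edges.

Now let $\Gamma$ be a map as in the lemma. Counting edges shows that its arc system has at most $N_m+r$ crossings. Apply the following steps as long as possible.

- If an arc crosses itself, discard the loop between its two visits to that point.
- If two simple arcs cross at two points, exchange their subarcs between these points.

Each step smooths one or two crossings, lowers the number of crossings, and preserves the matching of the terminals. At the end, all arcs are simple and any two cross at most once. The endpoints of two arcs interleave exactly when their colors differ, so the final system is reduced. Thus at most $r$ crossings were smoothed.

In $\Gamma$, split each smoothed crossing into two vertices according to its smoothing, and join them by a new edge. The resulting map $\Gamma^+$ has at most $E_m+2r$ edges and contains a subdivision of the map of a reduced system. So there are at most $Z(m)2^{O(r\log(2+E_m/r))}$ choices for $\Gamma^+$. We recover $\Gamma$ by choosing at most $r$ edges of $\Gamma^+$ to contract, which costs another factor $2^{O(r\log(2+E_m/r))}$. ∎

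Take a wiring diagram of $km$ pseudolines and group them into $k$ consecutive blocks of size $m$. Append a fixed diagram that reverses each block again. This gives an arc system of order $m$ with $N_m+km(m-1)$ crossings. Its map, together with a root edge, determines the original arrangement. Lemma 7 with $r=2km^2$ gives $B_{km}\le Z(m)2^{O(km^2\log k)}$. As $B_n$ is nondecreasing,
$$c^+\le \frac{L_k}{k^2}+O\Big(\frac{\log k}k\Big),\tag{4}$$
with an absolute implied constant. Theorem 3 follows from (4) and the next proposition by letting $k\to\infty$.

### 5.2 Scaling up

**Proposition 8.** $c^-\ge L_k/k^2$.

*Proof.* From now on, implied constants depend only on $k$, and all distances use the maximum norm.

**Step 1: a profile shared by many tilings.** A tiling $T$ of order $m$ has a height function $h_T:P\to[0,1]^k$. It vanishes at the origin, increases by $e_i/m$ along each edge $v_i/m$, and is affine on tiles. A vertex of height $(h_1,\dots,h_k)$ is located at $\sum_i h_iv_i$. For every $\theta\in(0,1)^k$, the level curves $m(h_T)_i\in\theta_i+\mathbb Z$ form the reduced system dual to $T$, with one crossing in each tile.

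All height functions, of all orders, agree on $\partial P$ and are $\Lambda$-Lipschitz for some $\Lambda=\Lambda(k)$. The $\Lambda$-Lipschitz maps with these boundary values form a compact set in the uniform norm. Hence one of them, $h$, satisfies
$$\limsup_{m\to\infty} m^{-2}\log\#\{T\text{ of order }m:\ \|h_T-h\|_\infty<\delta\}=L_k$$
for every $\delta>0$. Otherwise the compact set would be covered by finitely many balls, each with a smaller growth rate.

Fix a small $\varepsilon>0$. Call a square $Q\subseteq P$ of the grid $\eta\mathbb Z^2$ *good* if some affine $\Lambda$-Lipschitz map $f_Q$ satisfies $|h-f_Q|\le\varepsilon\eta$ on $Q$. Every interior point at which $h$ is differentiable lies in a good square for all sufficiently small $\eta$. By Rademacher's theorem, almost every point is of this kind. So we can fix $\eta\le1$ such that the good squares cover all of $P$ except area at most $\varepsilon$.

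Next fix $m$ such that

- $m\ge1/(\varepsilon\eta)$ and $\log(m+1)\le\varepsilon\eta^2m^2$;
- the set $\mathcal T$ of tilings of order $m$ with $\|h_T-h\|_\infty<\varepsilon\eta$ has at least $2^{(L_k-\varepsilon)m^2}$ members.

**Step 2: patching.** Let $q$ be a large integer and put $M=qm$. For a good square $Q$, let $Q^-$ be the concentric closed square obtained by removing a margin of width $\varepsilon\eta$.

Divide $Q$ into $q^2$ equal subsquares. Let $J$ be the set of positions of those contained in $Q^-$. This set is the same for every $Q$, and $|J|=(1-O(\varepsilon))q^2$. For $\alpha\in J$, let $\varphi_{Q,\alpha}$ be the homothety of ratio $1/q$ from $Q$ onto its subsquare $\alpha$. Call $\varphi_{Q,\alpha}(Q^-)$ a *patch*. The patches cover all of $P$ except area $O(\varepsilon)$.

Take any tuple $(T_\alpha)\in\mathcal T^J$. Set $H=h$ on $\partial P$, and define $H$ on the patches by
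$$H(\varphi_{Q,\alpha}(z))=\frac{h_{T_\alpha}(z)}q+\gamma_{Q,\alpha}\qquad(z\in Q^-).$$
Here $\gamma_{Q,\alpha}\in(M^{-1}\mathbb Z)^k$ is chosen within $1/M$ of $f_Q(\varphi_{Q,\alpha}(z))-f_Q(z)/q$, a vector that does not depend on $z$.

On each patch in $Q$ we have
$$|H-f_Q|\le3\varepsilon\eta/q,\qquad |H-h|\le4\varepsilon\eta .$$
Distinct patches in the same $Q$ are at distance at least $2\varepsilon\eta/q$. Each patch is at distance at least $\varepsilon\eta$ from $\partial P$ and from the patches of other squares. Hence $H$ is $(\Lambda+8)$-Lipschitz on its domain $Y$. Extend it to $P$ by
$$H_i(z)=\min_{y\in Y}\big(H_i(y)+(\Lambda+8)|z-y|\big).$$
The extension has the same Lipschitz bound. It is piecewise linear, because $Y$ is polygonal, $H$ is piecewise linear on $Y$, and the norm is polyhedral.

**Step 3: the level curves.** Let $\Theta$ be the plane graph consisting of $\partial P$, the patch boundaries, and one horizontal segment for each patch. This segment runs left from the midpoint of the patch's left side to the next patch or to $\partial P$. The graph $\Theta$ is connected and independent of the tuple. It has $O(q^2/\eta^2)=O(\varepsilon M^2)$ vertices and total length $O(q/\eta)$.

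Choose $\theta\in(0,1)^k$ uniformly at random, and draw the level curves $MH_i\in\theta_i+\mathbb Z$ in color $i$. Since $H$ is piecewise linear, almost surely these are finitely many arcs and closed curves, in general position with each other and with $\Theta$. Each level of $H_i$ strictly between 0 and 1 occurs at exactly two points of $\partial P$. So the arcs form an arc system of order $M$.

Because $M\gamma_{Q,\alpha}$ is integral, the curves in a patch are a scaled copy of the curves of $T_\alpha$ in $Q^-$. The patches therefore contain at most $|J|N_m\le N_M$ crossings in total.

The expected number of crossings in a region $W$ is
$$M^2\sum_{i<j}\int_W|\det(\nabla H_i,\nabla H_j)|=O(M^2\operatorname{area}W).$$
So the expected number outside the patches is $O(\varepsilon M^2)$. The expected number of intersections with $\Theta$ is $O(Mq/\eta)=O(\varepsilon M^2)$. Fix a generic $\theta$ for which the sum of these two counts is $O(\varepsilon M^2)$.

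Let $\Gamma$ be the component containing $\Theta$ in the union of $\Theta$ and the curves. It has at most $N_M+O(\varepsilon M^2)$ vertices, all of degree at most 4. So it has at most $E_M+O(\varepsilon M^2)$ edges. Put $\varepsilon'=\varepsilon\log(1/\varepsilon)$. By Lemma 7, at most $Z(M)2^{O(\varepsilon'M^2)}$ maps $\Gamma$ arise as the tuple varies.

**Step 4: recovering the tuple.** We show that each $\Gamma$ arises from at most $2^{O(\varepsilon'M^2)}$ tuples.

Specify which edges and vertices of $\Gamma$ come from $\Theta$, and specify a directed root edge at a fixed corner of $P$. For each curve edge incident with $\Theta$, specify its color $i$ and the side on which $H_i$ is larger. Only $O(\varepsilon M^2)$ objects are marked, so there are $2^{O(\varepsilon'M^2)}$ choices.

A rooted map has no nontrivial automorphism, so these data identify every patch as a face of $\Theta$. Every curve in a patch reaches the patch boundary, because a reduced system has no closed curves. We therefore know all curves in each patch, with their colors and increasing sides.

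The curves cut a patch into regions, each corresponding to a vertex of $T_\alpha$. Crossing a curve of color $i$ changes the height of that vertex by $\pm e_i/m$, with known sign. Specify the height for one region of each patch. This takes
$$(m+1)^{O(q^2/\eta^2)}=2^{O(\varepsilon M^2)}$$
choices, and determines the heights for all regions.

The four heights around a crossing determine its tile. Thus we know a set of tiles of $T_\alpha$ that includes every tile lying in the interior of some $Q^-$.

Tiles have diameter at most $2/m\le2\varepsilon\eta$. So the remaining tiles of $T_\alpha$ cover area $O(\varepsilon)$, and there are $O(\varepsilon m^2)$ of them. Insert them one at a time, each along an edge of the uncovered region chosen by a fixed rule. Each insertion has $O(1)$ choices. Over all $\alpha$, this gives $2^{O(\varepsilon M^2)}$ completions.

**Step 5: conclusion.** Steps 3 and 4 give $|\mathcal T|^{|J|}\le Z(M)2^{O(\varepsilon'M^2)}$. Hence, for all large $q$,
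$$\log Z(qm)\ge(L_k-O(\varepsilon'))(qm)^2 .$$
For large $n$, take $q=\lfloor n/(km)\rfloor$. Then $B_n\ge B_{kqm}\ge Z(qm)$, so $c^-\ge(L_k-O(\varepsilon'))/k^2$. Letting $\varepsilon\to0$ proves the proposition, and with it Theorem 3. ∎

## References

1. T. Biedl, E. Chambers, I. Kostitsyna, G. Rote. Sweeping $x$-monotone pseudolines. arXiv:2507.21322, 2025.
2. D. E. Knuth. *Axioms and Hulls*. Lecture Notes in Computer Science 606, Springer, 1992.
3. S. Felsner. On the number of arrangements of pseudolines. *Discrete Comput. Geom.* 18, 1997.
4. S. Felsner, P. Valtr. Coding and counting arrangements of pseudolines. *Discrete Comput. Geom.* 46, 2011.
5. J. Dallant. Improved bound on the number of pseudoline arrangements via the Zone Theorem. arXiv:2502.20909, 2025.
6. F. Cortés Kühnast, J. Dallant, S. Felsner, M. Scheucher. An improved lower bound on the number of pseudoline arrangements. *SoCG 2024*, LIPIcs 293, 43:1–43:18.
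7. A. Dumitrescu, R. Mandal. New lower bounds for the number of pseudoline arrangements. *J. Comput. Geom.* 11, 2020; arXiv:1809.03619.
8. M. J. Samuel. Word posets, with applications to Coxeter groups. *WORDS 2011*; arXiv:1108.3638.
9. S. Elnitsky. Rhombic tilings of polygons and classes of reduced words in Coxeter groups. *J. Combin. Theory Ser. A* 77, 1997.
10. A. V. Anisimov, D. E. Knuth. Inhomogeneous sorting. *Int. J. Comput. Inform. Sci.* 8, 1979.
11. S. Fomin, R. P. Stanley. Schubert polynomials and the nilCoxeter algebra. *Adv. Math.* 103, 1994.
12. H. Cohn, R. Kenyon, J. Propp. A variational principle for domino tilings. *J. Amer. Math. Soc.* 14, 2001.
13. G. H. Hardy, J. E. Littlewood, G. Pólya. *Inequalities*. 2nd ed., Cambridge University Press, 1952.
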